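# Transitive expansive flows with arbitrary fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every $n\ge 431$, each finitely presented group is the fundamental group of a closed $n$-manifold carrying a transitive expansive flow without fixed points. In particular there are simply connected examples. The flows are continuous. We start from an attractor and a repeller of large dimension and collapse some arcs, so that pseudo-orbits can return from the first to the second. A connecting lemma that preserves the expansivity constant then turns these pseudo-orbits into orbits.

## 1. Introduction

A flow is expansive when an observer of limited precision, given unlimited time, can tell any two orbits apart. In low dimensions this forces the manifold to be topologically large. We show that in high dimensions it imposes no condition on the fundamental group, even if the flow is transitive.

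Following [BW], a continuous flow $\phi$ on a compact metric space is *expansive* if for every $\varepsilon>0$ there is $\delta>0$ with the following property. If $h\colon\mathbb R\to\mathbb R$ is continuous, $h(0)=0$ and $d(\phi_t p,\phi_{h(t)}p')<\delta$ for all $t$, then $p'=\phi_s p$ for some $|s|<\varepsilon$. The flow is *transitive* if for all nonempty open sets $U,V$ there is $t>0$ with $\phi_t(U)\cap V\ne\emptyset$.

**Theorem 1.1.** *Let $G$ be a finitely presented group and let $n\ge431$. There is a closed connected smooth $n$-manifold with fundamental group $G$ that carries a continuous, transitive, expansive flow without fixed points.*

An example shows where expansivity will come from. Suppose that orbits cross a box with transverse coordinates $(\alpha,v)\in\mathbb R^2$. Suppose also that differences in $\alpha$ are expanded both as $t\to+\infty$ and as $t\to-\infty$, while nothing is known about $v$. Two orbits that always stay close must enter the box with the same $\alpha$ and leave it with the same $\alpha$. If the holonomy of the box is
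$$(\alpha,v)\longmapsto(\alpha+\varepsilon v,\,v),$$
they must have the same $v$ as well. We call such a box a *recorder*. When many coordinates behave like $\alpha$, recorders leave us free to choose the dynamics in the remaining directions.

Let us place the theorem among earlier results. Artigue [Ar] restated the expansivity of a flow as the isolation of the diagonal for a partial flow on local cross sections. He deduced that these sections always carry a hyperbolic metric of catenary type. Thus every expansive flow resembles an Anosov flow at small scales, and one wants to know how much of the global theory follows.

In low dimensions a great deal does. Expansive homeomorphisms of surfaces are pseudo-Anosov [Hi, Le]. Expansive flows on $3$-manifolds preserve singular foliations [IM, Pa], and the fundamental group then grows exponentially [Pa], as it does for codimension one Anosov flows [PT]. Wandering orbits allow other behavior, as the example of Franks and Robinson [FR] shows, so the structure theorems in higher dimensions assume recurrence [Vi, ABP]. See [LC] for a survey with open problems.

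Theorem 1.1 shows that recurrence does not restore any restriction on the fundamental group. We know of no earlier transitive expansive flow on a closed simply connected manifold. Our flows are only continuous, the theorem does not decide the corresponding question for Anosov flows, and we have not tried to optimize the number $431$.

Several ingredients have known ancestors. Gluing an attractor to its mirror image comes from [FR]. Recorders are elementary relatives of the corrugations of Nash and Gromov [Gr]. The bridge of Section 4.5 is a family of fake singularities, in the sense of [Ar], multiplied by a circle, as in one half of Wilson's plug [Wi]. Obtaining transitivity from perturbations along thin tubes and Baire's theorem goes back to Oxtoby and Ulam [OU]. The difficulty is to make such perturbations without losing the expansivity constant.

The paper is organized as follows. In Section 2 we state expansivity in a form that passes to limits. Recorders are constructed in Section 3. In Section 4 we define the manifold and an initial flow, and in Section 5 we prove that this flow is expansive. Section 6 contains the connecting lemma and the proof of the theorem.

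## 2. Expansive flows

### 2.1. Local cross sections

Let $\phi^0$ be a flow on a compact metric space $(M,d)$. A *clock* is a continuous function $t$ on an open set such that $t(\phi^0_sp)=t(p)+s$ along orbit segments contained in that set.

Suppose that the domains of finitely many clocks $t_l$ cover $M$, and take a subordinate partition of unity $\rho_l$. Choose $\delta_0>0$ so that the domain of $t_l$ contains the closed $\delta_0$-neighborhood of $\operatorname{supp}\rho_l$. For $d(p,p')\le\delta_0$ put
$$\tau(p,p')=\sum_l\rho_l(p)\,\big(t_l(p')-t_l(p)\big).$$
The sets $\{\tau(p,\cdot)=0\}$ play the role of the local cross sections in [Ar, Section 5].

Fix $s_0>0$ such that $\phi^0$ moves points by less than $\delta_0/16$ in times $|s|\le2s_0$. Let $\mathcal T$ be the set of flows that have the $t_l$ as clocks and move points by at most $\delta_0/4$ in these times. This is a complete metric space under uniform convergence on $[-1,1]\times M$, and its elements have no fixed points.

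We always take $\delta\le\delta_0/4$ so small that $|t_l(p)-t_l(p')|\le s_0/2$ whenever $d(p,p')\le\delta$ and $p$ is within $\delta_0/2$ of $\operatorname{supp}\rho_l$.

**Definition 2.1.** A *$\delta$-pair* for $\phi\in\mathcal T$ consists of two paths $p_t=\phi_tp$ and $p'_t=\phi_{\kappa(t)}p'$, with $\kappa$ continuous and $\kappa(0)=0$, such that
$$d(p_t,p_t')\le\delta\quad\text{and}\quad\tau(p_t,p_t')=0\qquad\text{for all }t.$$
It is *trivial* if $p_t=p_t'$ for all $t$.

**Lemma 2.2.**

1. *For every $\delta$-pair, $|\kappa(t+s)-\kappa(t)-s|\le s_0/2$ when $|s|\le s_0$. The modulus of continuity of $\kappa$ depends only on that of $t\mapsto p_t$.*
2. *If for some $t$ the points $p_t,p'_t$ lie on an orbit segment of duration at most $s_0$, the pair is trivial.*
3. *The flows with no nontrivial $\delta$-pair are expansive and form a $G_\delta$ subset of $\mathcal T$.*

*Proof.* For $|s|\le s_0$, the equation $\tau(p_{t+s},\phi_up'_t)=0$ has exactly one solution with $|u|\le2s_0$. By continuity this solution is $\kappa(t+s)-\kappa(t)$, so
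$$\kappa(t+s)-\kappa(t)=s-\sum_l\big(\rho_l(p_{t+s})-\rho_l(p_t)\big)\big(t_l(p_t')-t_l(p_t)\big).$$
The terms containing $\rho_l(p_t)$ add up to $\tau(p_t,p_t')=0$. This gives (1). Since $\tau(p,\phi_up)=u$, it also gives (2).

Suppose that two reparametrized orbits stay sufficiently close. Sliding the second by $-\tau$ produces a $\delta$-pair. If that pair is trivial, the initial points differ by a short time. This proves expansivity.

By (1) and the Arzelà–Ascoli theorem, the flows having a $\delta$-pair with $d(p_0,p'_0)\ge1/k$ form a closed set for each $k$. This proves the rest of (3). ∎

### 2.2. Collapsing arcs

**Lemma 2.3.** *Let $Y$ be a closed manifold and let $Y\times[0,1]$ be smoothly embedded, with positive codimension, in a closed manifold $N$. The space obtained by collapsing each arc $\{y\}\times[0,1]$ to a point is homeomorphic to $N$.*

*Proof.* A neighborhood of $Y\times[0,1]$ has the form $\mathbb R\times\nu$, with $\nu$ a Euclidean vector bundle over $Y$. Take a map $(u,v)\mapsto(f(u,|v|),v)$ that is the identity outside a compact set. Choose $f(\cdot,r)$ to be an increasing homeomorphism for $r>0$, and $f(\cdot,0)$ to be monotone and to collapse exactly $[0,1]$. This map induces the homeomorphism. ∎

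## 3. Suspensions and recorders

### 3.1. Suspensions

For $k\ge2$ there is $L_k\in SL(k,\mathbb Z)$ with distinct positive eigenvalues, exactly one of which is less than $1$. For example, the polynomial $1+t\prod_{i=1}^{k-1}(t-10i)$ has a root in $(-1,1)$ and a root in each interval $(10i-1,10i+1)$, and we may square its companion matrix.

Let $B_k$ be the mapping torus of $L_k$, with its suspension flow and its projection $\theta\colon B_k\to\mathbb R/\mathbb Z$. This flow is Anosov and transitive.

**Lemma 3.1.** *After replacing $L_k$ by a power, $B_k\times D^2$ embeds in $\mathbb R^{k+3}$.*

*Proof.* We use the following theorem of Ding, Liu, Wang and Yao [DLWY]: for the standard embedding $T^k\subset\mathbb R^{k+2}$, the elements of $SL(k,\mathbb Z)$ that extend to diffeomorphisms of $\mathbb R^{k+2}$ form a subgroup of finite index.

Hence a power of $L_k$ extends to an orientation preserving diffeomorphism of $\mathbb R^{k+2}$, and such a diffeomorphism is isotopic to the identity. The isotopy embeds the mapping torus in $S^1\times\mathbb R^{k+2}\subset\mathbb R^{k+3}$. The normal bundle is an oriented plane bundle. Its Euler class vanishes because the ambient space is Euclidean, so it is trivial. ∎

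We fix such powers from now on. On the universal cover $\mathbb R^k\times\mathbb R$ of $B_k$ we use coordinates $(x,\theta)$, with $x$ constant along orbits. In a basis of eigenvectors write $x=(\alpha,\sigma)$, where $\alpha=(\alpha_1,\dots,\alpha_{k-1})$ is unstable and $\sigma$ is stable.

The group $\Gamma_k=\pi_1(B_k)$ acts affinely on the space of $\alpha$. The action is faithful, because the stable line contains no nonzero integer vector. Each nontrivial element has at most one fixed point, so only countably many values of $\alpha$ have nontrivial stabilizer.

Given a smooth map $\theta\colon Y\to\mathbb R/\mathbb Z$, let $B_k(Y)$ be the pullback of $B_k$. It is a flat torus bundle over $Y$, with local fiber coordinates $x=(\alpha,\sigma)$ and a zero section $\{x=0\}$. A path in it is *horizontal* if $x$ is constant along it.

For two nearby points, the differences $\Delta\alpha_i$ and $\Delta\sigma$ are defined up to positive factors, so their vanishing is meaningful. The following fact will be used throughout.

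> **(∗)** Let two horizontal paths stay close to each other. If the real lift of $\theta$ along them tends to $+\infty$, then $\Delta\alpha=0$. If it tends to $-\infty$, then $\Delta\sigma=0$.

Indeed, $\Delta x$ is constant in flat coordinates, and its actual size is multiplied by $L_k$ at each turn.

### 3.2. Recorders

**Lemma 3.2.** *Let $\dim Y=D$, let $Y_0\subset Y$ be compact, and let $Y_1$ be a neighborhood of $Y_0$. Let $I\subset\{1,\dots,k-1\}$ have $4D+4$ elements. There is a diffeomorphism $h$ of $B_k(Y)$ with these properties:*

- *it is compactly supported over $Y_1$, preserves every fiber, and changes only the coordinates $\alpha_i$ with $i\in I$;*
- *it is isotopic to the identity through maps of the same kind;*
- *$(\alpha,\alpha\circ h)$ is an immersion at every point over $Y_0$.*

*Proof.* Take two functions $\rho_1,\rho_2$ with compact supports in $Y_1$, each support being sent by $\theta$ into an arc. Choose them so that near every point of $Y_0$ one of them equals $1$. Trivialize the bundle over each support.

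Take the $2D$ components of an immersion $Y\to\mathbb R^{2D}$. Add to them $\cos2\pi x_m$ and $\sin2\pi x_m$, where $x_m$ is a standard coordinate of the torus that is not constant on the stable line. Multiplying these $2D+2$ functions by $\rho_1$ and by $\rho_2$ gives functions $f_i$, $i\in I$.

Let $h$ add $\varepsilon f_i$ to $\alpha_i$, in the trivialization used to define $f_i$. For small $\varepsilon$ this is a diffeomorphism with the first two properties. A vector over $Y_0$ that is killed by $d\alpha$ and $d(\alpha\circ h)$ is killed by every $df_i$. Its components along $Y$ and along $\sigma$ therefore vanish. ∎

Suppose that $B_k(Y)$ is a cross section of a flow. Using the isotopy, we can change the flow in a thin collar so that the holonomy is composed with $h$. We call this a *recorder*, and we say that it is *active* over $Y_0$. By compactness, Lemma 3.2 gives the following.

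> **(∗∗)** Two sufficiently close orbits coincide if one of them crosses the active part of a recorder and $\Delta\alpha=0$ both before and after the crossing.

## 4. The initial flow

Fix $G$, generated by $g\ge1$ elements, and put $a=n-9\ge422$.

### 4.1. The base

On $W_0=B_5\times D^3$ take the product of the suspension flow with the contraction $\dot z=-z$. Denote the unstable coordinates of $B_5$ by $y=(y_1,\dots,y_4)$.

In a small flat chart of $\partial W_0$ let $(r,\vartheta)$ be polar coordinates in the $(y_1,y_2)$-plane. Consider the annulus $\Sigma$ given by
$$r=\varepsilon(1+j),\qquad\theta=\varepsilon j,\qquad 0\le j\le1,$$
with the other coordinates fixed. Near $\Sigma$ we use coordinates $(\vartheta,j,w)$, in which $\Sigma\subset\{w=0\}$ and $\partial_\vartheta$ is the rotation of the $(y_1,y_2)$-plane.

Choose disjoint closed curves $e_0,\dots,e_{2g-1}$ in $\partial W_0$, all of them sections of $\theta$, such that:

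- $e_0$ is the product of the zero section of $B_5$ with a point of $S^2$;
- for $i\ge1$, the coordinates $(y_3,y_4)$ define an immersion of $e_i$;
- the curves meet $\Sigma$ only at two points $z_0,z_1\in e_1$, with $j(z_0)=0$ and $j(z_1)=1$.

These conditions can be met by general position.

Attach round $1$-handles $S^1\times[-1,1]\times D^7$ along the pairs $(e_0,e_1),(e_2,e_3),\dots$, using attaching maps that preserve $\theta$ (see [As]). On each handle take the flow
$$\dot\theta=1,\qquad\dot u=u,\qquad\dot v=-v.$$
We obtain an orientable $9$-manifold $W$ with a vector field that points inward along $\partial W$ and satisfies $\dot\theta=1$. Its nonwandering set consists of $B_5\times\{0\}$ and $g$ closed orbits of saddle type. The $2g$ unstable separatrices of the saddles are cylinders, and they cross $\partial W_0$ in the curves $e_i$.

Let $W^*$ be a copy of $W$ with the reversed field, and form the double
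$$F=W^*\cup(\partial W\times[-3,3])\cup W.$$
The flow crosses the collar at unit speed from $W^*$ to $W$. Extend $\theta$ to $F$ symmetrically. Then $\dot\theta=-1$ on $W^*$.

Extend the collar coordinate to a *level* function $\lambda$ that is odd under the mirror symmetry and strictly increasing along wandering orbits. We take $\partial W_0$ to be the regular level $\lambda=4$. An orbit that crosses $\partial W_0$ outside the curves $e_i$ has previously crossed $\partial W_0^*$ at the mirror point. We transport the coordinates $(\vartheta,j,w)$ along orbits from $\partial W_0$ and from $\partial W_0^*$, and by the last remark the two definitions agree.

Take a smooth function $\ell(j)$ that equals $4$ for $j\le1/4$, equals $-4$ for $j\ge3/4$, and has negative derivative in between. Define
$$\Sigma'=\{w=0,\ 0\le j\le1,\ \lambda=\ell(j)\}\subset F.$$
This annulus meets an unstable separatrix of $W$ only at $z_0$, and a stable separatrix of $W^*$ only at the mirror of $z_1$. The functions $(\vartheta,j,w,\lambda)$ are coordinates near $\Sigma'$, and $\theta$ has a real lift there.

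### 4.2. The bundle

Let $N_1=B_a(F)$, an $n$-manifold, with the horizontal lift of the flow of $F$. From now on $x=(\alpha,\sigma)$ denotes its fiber coordinates, and $\Gamma=\Gamma_a$.

Over the nonwandering set of $W$ we have the *lower pieces*. One is an attractor $A$, the suspension of $L_a\times L_5$. The others are $g$ saddles, each a copy of $B_a$. Their mirror images are the *upper pieces*.

Let $\Lambda$ be the annulus lying over $\Sigma'$ in the zero section. Split the indices $1,\dots,a-1$ into sets $I^-$, $I^+$ and $I$, of sizes $36$, $36$ and $a-73$.

We now make three modifications with disjoint supports.

### 4.3. Two recorders

The annulus $\Sigma'$ meets the levels $\pm2$ in circles $\{j=j^\pm\}$, with $j^+\neq j^-$. In $\partial W$ take disjoint neighborhoods $D^\pm$ of these circles, of the form
$$D^\pm=\{|j-j^\pm|<\varepsilon,\ |w|<\varepsilon\}.$$
At level $\pm2$ insert a recorder that uses the indices $I^\pm$, is active over $\partial W\setminus D^\pm$, and has support disjoint from $\Lambda$. This is possible by Lemma 3.2, since $\dim\partial W=8$.

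### 4.4. Surgery

There are surjections
$$\pi_1(N_1)\to\pi_1(W)\to F_g\to G,$$
where $F_g$ is the free group on the handles. The kernel of the composition is normally generated by finitely many elements.

The manifold $W$ has a spine of codimension three, so $\pi_1(\partial W)\to\pi_1(W)$ is onto. Hence these elements can be represented by disjoint embedded loops in the level $E=\{\lambda=0\}$. By general position we may assume that $\alpha_I=(\alpha_i)_{i\in I}$ is an immersion on each loop, and that the orbit segments $|\lambda|\le1$ through the loops miss $\Lambda$. We describe the surgery for one loop.

Put $K=a-74$. The plaques $\{\alpha_I=\text{const}\}$ in $E$ have dimension $81$. Parametrize the loop by $s\in S^1$, and the plaque through each of its points by $v\in D^{81}$. Then translate these plaques in the $\alpha_I$-directions by $\xi\in D^K$, along a complement to the $\alpha_I$-velocity of the loop. All the bundles involved are orientable, hence trivial over the loop.

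This gives coordinates $(s,\xi,v)$ on a thin tube around the loop, with two properties:

- two nearby points have $\Delta\alpha_I=0$ if and only if they have the same $(s,\xi)$;
- changing $\xi$ changes only $\alpha_I$, and leaves the point of $F$ fixed.

Let $C=B_k$ with $k=K-3$, and call its unstable coordinates $\beta$. By Lemma 3.1, embed $C\times D^2$ in $D^K$. The tube then contains $C\times V$, where $V=S^1\times D^{83}$ and the disc is normalized to have radius one. Flowing gives a box $C\times V\times[-1,1]$.

Attach a $2$-handle to $V\times[0,1]$ along the core circle of $V\times\{0\}$. Double the result along the new boundary part $V'$, and call the double $P$. Then $P$ is obtained from $V\times[-1,1]$ by surgery on the core circle.

The manifold $P$ has a symmetric gradient-like field $Y_P$, which is the original field near the boundary and outside radius $1/4$. It has two zeros. One zero $b$, at level $1/2$, has a two-dimensional unstable manifold that leaves $P$ through the core circle of $V\times\{1\}$. The other is its mirror $b^*$. The middle level is $V'$.

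Replace the box by $C\times P$, with the field
$$Y_P+f\,X_C.$$
Here $X_C$ is the suspension field of $C$. The function $f$ on $P$ equals $1$ near $b$, equals $-1$ near $b^*$, and vanishes away from these two points.

The *core* of the surgery is $C$ times the part of $P$ obtained from radius at most $1/2$. At the level $C\times V'$ insert a recorder for the coordinates $\beta$, active on the core and supported within radius $3/4$. Here Lemma 3.2 is applied with $Y=S^1\times\operatorname{int}V'$, of dimension $85$. It needs $344$ indices, and $k-1=a-78\ge344$.

Outside radius $1/4$, the surgery changes only the coordinate in $C$. In terms of $N_1$, it changes only $\alpha_I$.

Topologically, we have replaced $C\times S^1\times D^{84}$ by $C\times D^2\times S^{83}$. Removing the first set does not change the fundamental group. By van Kampen's theorem, adding the second kills exactly the class of the loop. After all the surgeries we have a closed manifold $N$ with $\pi_1(N)=G$.

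### 4.5. The bridge

In a thin neighborhood of $\Lambda$, replace the field $X$ by
$$\mu X+\chi\,\partial_\vartheta .$$
Here $\partial_\vartheta$ is lifted horizontally. The function $\mu\ge0$ vanishes exactly on $\Lambda$, and $\chi\ge0$ equals $1$ near $\Lambda$. Outside a small box about $\Lambda$ we have $\mu=1$ and $\chi=0$.

This modification preserves $j$, $w$ and $x$. Near level $4$ it also preserves $y_3$ and $y_4$, and likewise near level $-4$. The annulus $\Lambda$ now consists of closed orbits, and we call it the *bridge*.

Denote the resulting field on $N$ by $X_0$. It has no zeros. Its *pieces* are the lower and upper pieces, the bridge, and the sets $C\times\{b\}$ and $C\times\{b^*\}$ of each surgery. The level increases strictly along orbits outside the pieces. So every orbit converges to a piece in each direction of time.

### 4.6. The quotient

Consider the separatrix through $e_0$, together with the two closed orbits that bound it. The part of $N$ over this cylinder is an invariant copy of $B_a\times[0,1]$, joining the first saddle to a subset of $A$. The flow on it covers the suspension flow of $B_a$.

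We collapse three families of arcs:

- each arc $\{\text{point}\}\times[0,1]$ of this set;
- each arc of its mirror image;
- each arc $\{\vartheta=\text{const}\}$ of the bridge.

Let $q\colon N\to M$ be the quotient map. By Lemma 2.3, $M$ is homeomorphic to $N$. The flow permutes the arcs, so it induces a continuous flow $\phi^0$ on $M$. In the quotient the first saddle becomes part of $A$, and from now on we count the two as one piece. We do the same for their mirrors. Distinct pieces then have disjoint images in $M$.

We single out three of the collapsed arcs:

- $J_1$, the arc $\{\theta=0,\ x=0\}$ in the first family;
- $J_2$, the arc of the bridge through the point over $z_0$;
- $J_3$, the mirror of $J_1$.

The functions $\theta$, $\vartheta$ and $-\theta$ descend to clocks near the three collapsed sets, and flow boxes give clocks elsewhere. Choose a finite cover by clocks such that only one of them, denoted $t_i$, is defined near $q(J_i)$. Normalize it so that $t_i(J_i)=0$. We use this cover in Section 2.1.

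## 5. Expansivity of the initial flow

**Proposition 5.1.** *If $\delta$ is small, $\phi^0$ has no nontrivial $\delta$-pair.*

*Proof.* Take a $\delta$-pair and lift its two orbits to $N$. At each time, the two points are either close in $N$ or both close to one collapsed arc.

Near a collapsed arc there is a single flat chart, and $x$ is constant on the arc. Hence $\Delta x$ is defined and small at all times outside the surgeries. The paths are horizontal except in the recorders and the surgeries, and there they are close in $N$. So (∗) applies.

The two orbits have the same limit piece in the future, and the same limit piece in the past. We have:

> **(5.1)** If the future limit is a lower piece or the bridge, then $\Delta\alpha=0$ for all large times. If the past limit is an upper piece or the bridge, then $\Delta\alpha=0$ for all very negative times.

For the lower and upper pieces this is (∗). For the bridge it holds because an orbit converging to $\Lambda$ eventually has $x=0$. In the same way, if both orbits converge to $A$ inside the part over $W_0$, then $\Delta y=0$ there.

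By Lemma 2.2(2), it is enough to find a time at which the two points lie on a common short orbit segment in $M$. We distinguish four cases.

*Case 1: the past limit is a lower piece, or the future limit is an upper piece.* The two situations are symmetric, so assume the first. The orbits stay at levels greater than $3$ and meet no recorder or surgery.

Suppose that neither orbit starts over a separatrix through some $e_i$ with $i\ge1$. Then in $M$ both lie in $q(A)$, or both lie in one of the uncollapsed saddles. The flows on these sets are Anosov, so the pair is trivial.

Otherwise one orbit starts over such a separatrix. Look at it just before it reaches level $4$ and the support of the bridge. The other orbit is then close to it in $N$, so it lies over the same separatrix. By (∗), applied to the past, $\Delta\sigma=0$.

If the future limit is the bridge, both orbits arrive over $z_0$ with $x=0$, so they coincide. If not, both converge to $A$, and $\Delta\alpha=0$ and $\Delta y=0$ in the future. The bridge preserves $x$, $y_3$ and $y_4$. Hence, on arrival, $\Delta x=0$ and $\Delta y_3=\Delta y_4=0$. Since $(y_3,y_4)$ immerses $e_i$, the orbits coincide.

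From now on we exclude Case 1.

*Case 2: the first orbit meets the core of a surgery.* Suppose that the pair enters $C\times P$ from outside. Its past limit is then an upper piece or the bridge, and $\alpha_I$ has not been changed so far. By (5.1), the two orbits enter with $\Delta\alpha_I=0$. They therefore have the same $(s,\xi)$, and in particular $\Delta\beta=0$.

Suppose instead that the pair comes from $C\times\{b^*\}$. Then $\Delta\beta=0$ by (∗), since $f=-1$ there. Similarly, $\Delta\beta=0$ in the future if the pair leaves $C\times P$ or converges to $C\times\{b\}$.

It follows that, if the first orbit crosses the middle level, then $\Delta\beta=0$ on both sides of the recorder. The orbits coincide by (∗∗).

If it does not cross the middle level, we may assume by symmetry that both orbits come from $C\times\{b\}$. If they stay in this set, we use the expansivity of the suspension flow. Otherwise they leave through $C\times S^1\times\{0\}$, where $v=0$. By (5.1) they leave with $\Delta\alpha_I=0$, hence with the same $(s,\xi)$. So they coincide.

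From now on we also exclude Case 2. Then neither orbit enters a surgery within radius $1/4$. Their projections to $F$ follow the flow of $F$, except in the support of the bridge.

*Case 3: the past limit or the future limit is the bridge.* By symmetry assume that it is the past limit. If one orbit lies in $\Lambda$, the other stays near $\Lambda$ forever and so lies in $\Lambda$ too. Both then project to the single closed orbit $q(\Lambda)$, and the pair is trivial.

Otherwise both leave the support of the bridge at nearby points with $w=0$ and $x=0$. Since Case 1 is excluded, their projections to $F$ are orbits through $\Sigma\subset\partial W_0$, and they converge to $A$. Thus $\Delta y=0$. The coordinates $(y_1,y_2)$ immerse $\Sigma$, so the two orbits leave the support at the same point.

*Case 4: the orbits go from an upper piece to a lower piece.* Each coordinate $\alpha_i$ is changed in at most one place. This place is level $-2$, a surgery, or level $2$, according to whether $i$ lies in $I^-$, $I$ or $I^+$. By (5.1), $\Delta\alpha_i=0$ before and after that place. Hence $\Delta\alpha=0$ on both sides of both recorders of Section 4.3.

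The coordinates $(j,w)$ are preserved along the way, and $D^-\cap D^+=\emptyset$. So the first orbit crosses the active part of at least one of the two recorders. The orbits coincide by (∗∗). ∎

We fix such a $\delta$. We also need the infinitesimal form of Cases 2 and 4.

**Proposition 5.2.** *Let an orbit of $X_0$ go from level $-3$ to level $3$. If a tangent vector transported along it is killed by $d\alpha$ at both levels, then it is tangent to the orbit.*

*Proof.* Suppose that the orbit meets the core of a surgery. Then $d\alpha_I$ kills the vector at the entrance and at the exit. So $d\beta$ kills it on both sides of the recorder of that surgery.

If the orbit meets no core, then, as in Case 4, $d\alpha$ kills the vector on both sides of an active recorder. In either situation Lemma 3.2 gives the conclusion. ∎

## 6. Connecting orbits

### 6.1. Admissible fields

Let $\Omega\subset N$ be the union of the $X_0$-orbits on which $\lambda$ takes values both below $-3$ and above $3$. This set is open and is the product of a cross section with $\mathbb R$.

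Let $\Omega_0\subset\Omega$ be the open subset obtained by removing the orbits that meet the zero section at level $3$ or at level $-3$. Every orbit in $\Omega_0$ goes from an upper piece to a lower piece. The set $\Omega_0$ is disjoint from the collapsed arcs.

The complement of $\Omega_0$ lies in a countable union of invariant submanifolds of codimension at least two. Besides the orbits just removed, it is contained in the union of the following sets:

- the unstable sets of the lower pieces;
- the stable sets of the upper pieces;
- the stable and unstable sets of the bridge and of the surgery pieces.

The smallest codimension that occurs is two, for the stable set of $C\times\{b\}$ and its mirror.

We consider smooth fields $X$ on $N$ that satisfy the following two conditions.

**(A1)** The difference $X-X_0$ has compact support in $\Omega_0$. This support lies in fixed small neighborhoods of $J_1,J_2,J_3$, on which $dt_i(X)=1$.

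**(A2)** The flow of $X$ on $\Omega$ is *proper*: orbit segments with both ends in a given compact subset of $\Omega$ have bounded duration.

The fixed neighborhoods are taken so small that such fields induce flows in $\mathcal T$. The sets $\Omega$ and $\Omega_0$ remain invariant.

By (A2), every orbit in $\Omega$ eventually follows $X_0$ in the region $\{\lambda>3\}$, and this happens locally uniformly. In that region the orbit is horizontal. Project it to $B_a$, lift to the universal cover, and read off the coordinate $\alpha$. This defines the *future address*
$$\alpha^+\colon\Omega\to\mathbb R^{a-1}.$$
It is a multivalued submersion, constant along orbits, whose branches differ by elements of $\Gamma$. The *past address* $\alpha^-$ is defined in the same way.

We call $X$ *admissible* if it also satisfies:

**(A3)** $\ker d\alpha^-\cap\ker d\alpha^+=\mathbb RX$ on $\Omega$.

**(A4)** The induced flow on $M$ has no nontrivial $\delta$-pair.

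By Propositions 5.1 and 5.2, the field $X_0$ is admissible.

**Lemma 6.1.** *Let $X$ be admissible. Suppose that two forward half-orbits satisfy the conditions of a $\delta$-pair, and that one of them lies in $\Omega_0$. Then both converge to a lower piece. Moreover, $\Delta\alpha=0$ at every time after which both stay in $\{\lambda>3\}$ and outside the support of $X-X_0$. In particular, if both lie in $\Omega$, their future addresses agree modulo $\Gamma$. The symmetric statement holds for backward half-orbits.*

*Proof.* Both half-orbits eventually follow $X_0$, by (A1) and (A2). The one in $\Omega_0$ converges to a lower piece, so the other does too. Now apply (∗). ∎

### 6.2. The connecting lemma

We say that $U$ *leads to* $V$ if some point of $U$ reaches $V$ at a positive time.

Let $X$ be admissible. A *box at $J_i$* is a flow box $O=S\times(-\eta,\eta)$, where $S$ is a connected open neighborhood of $J_i$ in the hypersurface $\{t_i=0\}$. We require $O$ to lie in the fixed neighborhood of (A1), and we require $X=X_0$ on $O$. There are such boxes with $q(O)$ of arbitrarily small diameter.

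**Lemma 6.2.** *Let $X$ be admissible, let $O$ be a box at $J_i$, and let $U,V$ be open sets disjoint from $O$. Suppose that $U$ leads to $O$ and that $O$ leads to $V$. Then there is an admissible field, equal to $X$ outside $O$, for which $U$ leads to $V$.*

*Proof.* Put $m=\dim S=a+8$. In $S$, the kernels of $d\alpha^-$ and $d\alpha^+$ have dimension $9$.

*Step 1: a generic arc.* The points of $S$ whose backward orbit meets $U$ form a nonempty open set. So do the points whose forward orbit meets $V$. Join the first set to the second by an arc $c\colon[0,1]\to S$. By general position the arc lies in $\Omega_0$. We can also arrange the following conditions.

- **(G1)** If $u\ne u'$, no point of $\Omega$ has both the past address of $c(u)$ and the future address of $c(u')$, modulo $\Gamma$.
- **(G2)** The velocity $c'(u)$ never lies in $\ker d\alpha^-+\ker d\alpha^+$.
- **(G3)** The addresses $\alpha^\pm(c(u))$ have trivial stabilizers in $\Gamma$.

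For (G1), consider the triples $(p,z,z')$ with $z,z'\in S\cap\Omega$ and $p$ in one of countably many cross sections covering the orbits of $\Omega$. Impose
$$\alpha^-(p)\in\Gamma\alpha^-(z),\qquad\alpha^+(p)\in\Gamma\alpha^+(z').$$
These triples form countably many manifolds of dimension $3m-2(a-1)=m+18$. Their images in $S\times S$ have codimension at least $m-18\ge3$. By multijet transversality, the pairs $(c(u),c(u'))$ with $u\ne u'$ generically avoid them.

Condition (G2) avoids a subbundle of codimension $m-18$. Condition (G3) avoids countably many submanifolds of codimension $a-1$.

By (G1), distinct points of the arc lie on distinct orbits.

*Step 2: the perturbation.* Fix branches of $\alpha^\pm$ near the arc. By (G1) and (G2), $\alpha^+\circ c$ is an embedded arc in $\mathbb R^{a-1}$. By (A3) and (G2), the spaces $d\alpha^+(\ker d\alpha^-)$ form a bundle of rank $9$ along it, which does not contain its tangent direction.

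So there is a map $\zeta$ to $\mathbb R^9$, defined near this arc and vanishing on it, whose differential is injective on that bundle. Put $\omega=\zeta\circ\alpha^+$. Then $\omega\circ c=0$, and
$$(\alpha^-,\omega)\ \text{ is a local diffeomorphism near the arc.}\tag{6.1}$$

Extend $c'$ to a vector field $v$ near the arc that is tangent to the level sets of $\omega$. Take cutoffs $0\le\rho_k\le1$, equal to $1$ on the arc and supported in its $1/k$-neighborhood. Let $h_k$ be the time-one map of $\rho_kv$. Then
$$h_k(c(0))=c(1),\qquad\omega\circ h_k=\omega.$$

Let $\psi\ge0$ be a function supported in $(0,\eta)$ with integral one. In the box $O$ define
$$X_k=X+\psi(t_i)\,\rho_kv.$$
The holonomy of the box is now $h_k$. Denote by $T_k$ the tube $\operatorname{supp}\rho_k\times\operatorname{supp}\psi$.

For large $k$, every $X$-orbit passes through $T_k$ at most once. Otherwise (A2) would give, in the limit, an orbit segment of positive duration with both ends on the arc. This is impossible by (G1) and (A2).

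Therefore an $X_k$-orbit through the tube consists of the $X$-past of a point $z\in S$, followed by the $X$-future of $h_kz$. It follows that $U$ leads to $V$, and that (A1) and (A2) hold for $X_k$.

The addresses of such an orbit are $\alpha^-(z)$ and $\alpha^+(h_kz)$. Since $\zeta\circ\alpha^+\circ h_k=\omega$, property (A3) follows from (6.1). It remains to prove (A4) for large $k$.

*Step 3: a limit of pairs.* Suppose that infinitely many $X_k$ have a nontrivial $\delta$-pair. By (A4) for $X$, one of the two orbits meets $T_k$. The argument does not depend on which one, and we call it the first.

Shift time so that the first orbit crosses $S$ at time zero, at a point $z_k$. Passing to a subsequence, assume that
$$z_k\to c(u),\qquad h_kz_k\to c(u').$$
The fields $X_k$ are uniformly bounded. By Lemma 2.2(1) we may assume that both paths converge in $M$, uniformly on compact time intervals. The first limit path consists of the $X$-past of $c(u)$, a monotone motion along the arc, and the $X$-future of $c(u')$.

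We claim that the second orbit crosses $S$, at a bounded time, at a point $z_k'$ such that
$$z'_k\to c(u),\qquad h_kz'_k\to c(u').\tag{6.2}$$

Suppose first that the second orbit meets $T_k$ at bounded times. Let $c(r)$ and $c(r')$ be the limits of its entry and exit points. Apply Lemma 6.1 to the two limit paths. It shows that $c(r)$ has the past address of $c(u)$, and that $c(r')$ has the future address of $c(u')$, modulo $\Gamma$. By (G1), $r=u$ and $r'=u'$.

Otherwise the second limit path is a full orbit of $X$. By Lemma 6.1 it goes from an upper piece to a lower piece, so it lies in $\Omega$. It has the past address of $c(u)$ and the future address of $c(u')$. Hence $u=u'$ by (G1).

The monotone motion along the arc is then constant. So the limit is a $\delta$-pair for $X$, and it is trivial by (A4). Thus the second orbit crosses $S$ at points $z'_k\to c(u)$. It misses $T_k$ at bounded times, so $h_kz_k'=z_k'$. This proves the claim.

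*Step 4: the contradiction.* By (6.2) and (A2), there is a time $T$ with the following property for all large $k$. From time $T$ on, both orbits stay in $\{\lambda>3\}$ and outside the support of $X_k-X_0$. We take $T$ so large that at this time both orbits are near a lower piece. As in Lemma 6.1, $\Delta\alpha=0$ at time $T$.

The chosen branch of $\alpha^+$ determines lifts of both orbits to the universal cover of $B_a$. At time $T$, the two lifted points are close after applying some deck transformation $\gamma_k\in\Gamma$. Therefore
$$\alpha^+(h_kz'_k)=\gamma_k\,\alpha^+(h_kz_k).$$
The paths converge, so along a subsequence $\gamma_k$ is a constant $\gamma$. By (6.2), $\gamma$ fixes $\alpha^+(c(u'))$. By (G3), $\gamma$ is the identity.

Thus $\alpha^+(h_kz'_k)=\alpha^+(h_kz_k)$, and consequently $\omega(z'_k)=\omega(z_k)$. The same argument in the past gives $\alpha^-(z_k')=\alpha^-(z_k)$. By (6.1) and (6.2), $z'_k=z_k$ for large $k$.

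So the two points at time $T$ lie on the same orbit. Since $\gamma$ is the identity, their lifted coordinates $\theta$ are close. The time shift between them is bounded independently of $T$. For $T$ large, the segment joining them therefore lies near a lower piece, where $\dot\theta=1$. Hence this segment is short, and the pair is trivial by Lemma 2.2(2). This contradiction proves (A4). ∎

### 6.3. Proof of Theorem 1.1

Let $\mathcal A\subset\mathcal T$ be the set of flows induced by admissible fields. Its closure $\overline{\mathcal A}$ is a nonempty complete metric space. By (A4) and Lemma 2.2(3), the expansive flows contain a dense $G_\delta$ subset of $\overline{\mathcal A}$.

Fix nonempty open sets $U,V\subset M$. The flows for which $U$ leads to $V$ form an open subset of $\overline{\mathcal A}$. We show that this subset is dense.

Shrink $U$ and $V$ so that their closures avoid the images of the collapsed arcs, and regard them as subsets of $N$. Let $X$ be admissible. Take small disjoint boxes $O_1,O_2,O_3$ at $J_1,J_2,J_3$, disjoint from $U$ and $V$. The following three statements hold for every admissible field.

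**(a) $U$ leads to $O_1$, and $O_3$ leads to $V$.** The stable sets of the saddles are countable unions of hypersurfaces. So $U$ contains a point of $\Omega_0$ in the basin of $A$, off these hypersurfaces. By (A2), a neighborhood of this point eventually follows the product flow over $W_0$. The suspension flow on $A$ is transitive. Hence some point of this neighborhood accumulates on all of $A$, and in particular on an end of $J_1$. The second assertion is the mirror of the first.

**(b) $O_1$ leads to $O_2$.** Consider the orbit in the zero section that arrives over $z_0$. It comes from the closed orbit of the first saddle through an end of $J_1$. It converges to the circle $j=0$ of the bridge, which meets $J_2$. This orbit lies outside $\Omega_0$, so it is the same for all admissible fields.

**(c) $O_2$ leads to $O_3$.** The orbits issuing from the circle $j=1$ of the bridge leave its support at every angle $\vartheta$. One of them leaves over the stable separatrix through the mirror of $z_1$, in the zero section. It converges to the closed orbit through an end of $J_3$. This orbit also lies outside $\Omega_0$.

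We now apply Lemma 6.2 three times. A change in $O_1$, using (a) and (b), makes $U$ lead to $O_2$. A change in $O_2$, using (c), then makes $U$ lead to $O_3$. A change in $O_3$, using (a) for the current field, finally makes $U$ lead to $V$.

The final field is admissible and agrees with $X$ outside the three boxes. An orbit must leave the domain of the clock $t_i$ between two passages through $O_i$. So the number of passages in unit time is bounded independently of the boxes.

In $M$, an orbit segment of the new flow of duration one is therefore a concatenation of boundedly many segments of the old flow. The jumps between them are no larger than the diameters of the sets $q(O_i)$. These diameters can be made arbitrarily small, so the new flow is as close to the old one as we wish. This proves density.

Let $U$ and $V$ run through a countable basis of $M$. By Baire's theorem, there is a flow in $\overline{\mathcal A}$ that is both expansive and transitive. It has no fixed points because it belongs to $\mathcal T$. Finally, $M$ is homeomorphic to the closed smooth $n$-manifold $N$, and $\pi_1(N)=G$. ∎

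**Remark 6.3.** By [Ar, Section 5], these flows carry catenary metrics on their local cross sections. So the existence of such a hyperbolic metric, even together with a dense orbit, places no restriction on the fundamental group. The proof loses smoothness in the collapse and in the limit, and it does not decide whether a smooth flow as in Theorem 1.1 exists.
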